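\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Sub}{{\rm Sub}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\one}{{\bf 1}}
\newcommand{\e}{\varepsilon}

\title[Uniqueness up to finitely many constants]{Uniqueness up to finitely many constants and stability of solutions to complex Monge-Amp\`ere equations on compact Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all bounded solutions of $(\omega+dd^c u)^n=f\omega^n$ on a compact Hermitian manifold, for densities $0\leq f\in L^p$, $p>1$, with arbitrary zero set. They form a space isometric to a convex subset of $\R^N$, where $N$ is bounded in terms of $\|f\|_p$. For all such densities we prove a stability estimate with the K\"ahler exponent $1/n$, modulo finitely many averages. After multiplying $f$ by a generic smooth positive function, the averages can be dropped and the solution is unique up to a constant. We also show that the exponential regularization of the equation always converges.
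\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A K\"ahler metric is determined in its cohomology class by its volume form, and by Yau's theorem \cite{Yau78} this volume form can be prescribed freely. Both facts survive when the volume form degenerates. For densities in $L^p$, $p>1$, Ko{\l}odziej \cite{Kol98,Kol03} proved that the complex Monge-Amp\`ere equation has a continuous solution, that it is unique up to a constant, and that it depends continuously on the density. Many constructions of singular canonical metrics rest on these results.

We are concerned here with uniqueness and stability on a compact connected Hermitian manifold $(X,\omega)$ of dimension $n$. Fix $1<p<\infty$, and call \emph{density} any function $0\leq f\in L^p(X,\omega^n)$. The equation is
\begin{equation}\label{eq: MA}
(\omega+dd^c u)^n=cf\omega^n,
\end{equation}
where the $\omega$-psh function $u$ and the constant $c>0$ are both unknown. For smooth positive $f$ it was solved by Tosatti and Weinkove \cite{TW10}, following work of Cherrier \cite{Cher87}. For an arbitrary density $f\neq 0$, Ko{\l}odziej and Nguy\^en \cite{KN15} found a continuous solution, and the constant $c=c(f)$ is unique \cite{Ng16}. We set $c(0)=+\infty$, and say that $f$ is \emph{admissible} if $c(f)=1$. This can always be arranged by rescaling $f$. For admissible $f$ we let $\cS_f$ be the set of bounded solutions.

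The set $\cS_f$ is poorly understood, because the comparison principle fails when $\omega$ is not closed. Ko{\l}odziej and Nguy\^en \cite{KN19} proved uniqueness and stability when $f\geq c_0>0$, and asked for this hypothesis to be removed or weakened. Lu, Phung and T\^o \cite{LPT21} reached the stability exponent $1/n$, under the same hypothesis. Existence and regularity have since been developed in much greater generality \cite{GL23,Dan26,DZZ26,BLZ26}. To our knowledge, however, no bound on the size of $\cS_f$ was known for a general density.

\medskip
Our first main result describes $\cS_f$ for every $f$.

\begin{theorem}\label{thm: structure}
Let $f$ be an admissible density. There are an integer $N\geq 1$, bounded in terms of $X,\omega,p$ and $\|f\|_p$, disjoint compact sets $K_1,\dots,K_N$ of positive volume, and points $x_i\in K_i$ with the following properties.
\begin{enumerate}
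\item The difference of two solutions is constant on each $K_i$.
\item The map $u\mapsto (u(x_1),\dots,u(x_N))$ is an isometry, for the sup norms, from $\cS_f$ onto a closed convex set $\cB\subset\R^N$.
\item The set $\cB$ has non-empty interior, and is stable under coordinatewise maxima and under adding multiples of $(1,\dots,1)$.
\end{enumerate}
The space $\{u\in\cS_f : \sup_X u=0\}$ is homeomorphic to a closed ball of dimension $N-1$.
\end{theorem}

So the one free constant of the K\"ahler case is replaced by finitely many. Every value of $N$ occurs, already for smooth densities on $\mathbb{P}^3$ (Proposition \ref{prop: example}).

The quantitative counterpart of Theorem \ref{thm: structure} is a stability estimate which requires no lower bound on the densities.

\begin{theorem}\label{thm: stability}
For every $A\geq 1$ there are $r,C>0$, depending only on $X,\omega,p,A$, with the following property. Let $f,g$ be admissible densities with $\|f\|_p,\|g\|_p\leq A$, and let $(Q_j)$ be a finite partition of $X$ into Borel sets of diameter at most $r$. Then for all $u\in\cS_f$ and $v\in\cS_g$,
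\[
\|u-v\|_{\infty}\leq C\|f-g\|_p^{1/n}+2\max_j\frac{\big|\int_{Q_j}(u-v)f\omega^n\big|}{\int_{Q_j}f\omega^n},
\]
the maximum being taken over those $j$ for which the denominator is not zero.
\end{theorem}

The exponent is that of the K\"ahler case (see \cite{DZ10,LPT21}), and one partition serves for all the densities at once.

Both theorems come from the following notion. A Borel set $E$ is \emph{critical} for $f\neq0$ if $c(\one_Ef)=c(f)$. We call $f$ \emph{indecomposable} if it does not have two disjoint critical sets. When $\omega$ is K\"ahler, a critical set carries all the mass of $f$, so every nonzero density is indecomposable. In general this condition is a substitute for the lower bound on $f$, and it holds generically.

\begin{theorem}\label{thm: generic}
\begin{enumerate}
\item Let $\mathcal{K}\subset L^p$ be a weakly compact set of admissible indecomposable densities, for instance a single one, and let $A\geq1$. There is $C>0$ such that
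\[
\|u-v\|_\infty\leq C\|f-g\|_p^{1/n}
\]
whenever $f\in\mathcal{K}$, $g$ is admissible with $\|g\|_p\leq A$, and $u\in \cS_f$, $v\in\cS_g$ satisfy $\sup_Xu=\sup_Xv=0$. In particular $N=1$ for every $f\in\mathcal K$.
\item For every density $f\neq 0$, the set of $\psi\in C^\infty(X)$ such that $e^{\psi}f$ is indecomposable is open and dense in $C^\infty(X)$.
\item A density $f\neq0$ is indecomposable if there is a connected open set $\Omega$ such that $1/f\in L^\infty_{\rm loc}(\Omega)$ and $f=0$ a.e. outside $\Omega$.
\end{enumerate}
\end{theorem}

Note that the perturbation in (2) does not change the zero set of $f$. The admissible densities with $\|f\|_p\leq A$ and $f\geq c_0>0$ form a weakly compact set, so (1) and (3) contain \cite[Theorem 1.3]{LPT21}.

Finally, even when $N>1$ the equation has a preferred solution.

\begin{theorem}\label{thm: discount}
Let $f\neq0$ be a density. For $\lambda>0$ let $u_\lambda$ be the bounded solution of $(\omega+dd^cu_\lambda)^n=e^{\lambda u_\lambda}f\omega^n$. Then $u_\lambda-\lambda^{-1}\log c(f)$ converges uniformly, as $\lambda\to0$, to a solution of \eqref{eq: MA}.
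\end{theorem}

Compactness alone gives convergence only along subsequences, compare \cite{Ng16}.

\medskip
The proofs start from the barrier argument of Ko{\l}odziej \cite{Kol03}, in the form given in \cite[Lemma 3.4]{KN19} and \cite[Lemma 3.3]{LPT21}. There the level sets of $u-v$ are measured by their mass. We measure them by the constant $c(\one_Ef)$ instead, and we exploit the continuity of $c$ for the \emph{weak} topology of $L^p$. The stability estimate of \cite{LPT21} for the exponential equation, which extends \cite{GLZ18}, is used throughout Section \ref{sect: stability}. The proof of Theorem \ref{thm: generic}(3) localizes an estimate of \cite{KN19}.

The form of the results was suggested by ergodic control and weak KAM theory. The sets $K_i$ play the role of Ma\~n\'e's static classes, and Theorem \ref{thm: structure} is modelled on a theorem of Akian and Gaubert \cite{AG03} on convex monotone maps of $\R^m$. Theorem \ref{thm: generic}(2) parallels Ma\~n\'e's genericity theorem \cite{Man96}, and Theorem \ref{thm: discount} parallels the vanishing discount theorem of \cite{DFIZ16}. For Hamilton-Jacobi equations there may be infinitely many static classes. Here each class carries a definite amount of Monge-Amp\`ere mass, which forces finiteness.

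Two points are left open. The constants in Theorems \ref{thm: stability} and \ref{thm: generic} are obtained by compactness and are not effective. Also, when $f$ is decomposable we give no rate for the distance from $v\in\cS_g$ to the set $\cS_f$.

\medskip
\noindent{\bf Organization of the paper.}
Section \ref{sect: backgrounds} recalls the results we need and records the properties of the constant $c(f)$. Theorems \ref{thm: structure} and \ref{thm: discount} are proved in Section \ref{sect: structure}. Theorems \ref{thm: stability} and \ref{thm: generic} are proved in Section \ref{sect: stability}, which ends with the examples.

\section{Backgrounds}\label{sect: backgrounds}

We write $\omega_u=\omega+dd^cu$, with $dd^c=2i\partial\bar\partial$. Volumes and $L^p$ norms refer to $\omega^n$. Wedge products of the currents $\omega_u$, for bounded $\omega$-psh functions $u$, are defined as in \cite{BT82}. They are continuous under uniform convergence, and the Chern-Levine-Nirenberg inequality bounds their masses in terms of the sup norms of the potentials; see \cite{DK12,KN15}. A constant is \emph{uniform} if it depends only on $X,\omega,p$ and a given number $A\geq 1$.

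\begin{prop}[{\cite[Lemma 1.9]{Ng16}, \cite[Section 1.1]{GL23}}]\label{prop: mixed}
Let $u,v$ be bounded $\omega$-psh functions and $f,g$ densities with $\omega_u^n\geq f\omega^n$ and $\omega_v^n\geq g\omega^n$. Then
\[
\omega_u\wedge\omega_v^{n-1}\geq f^{1/n}g^{1-1/n}\omega^n,\qquad \omega_{\max(u,v)}^n\geq\min(f,g)\,\omega^n,
\]
and, for $0<t<1$,
\[
\omega_{(1-t)u+tv}^n\geq\big((1-t)f^{1/n}+tg^{1/n}\big)^n\omega^n\geq f^{1-t}g^t\omega^n .
\]
\end{prop}

The next statement replaces the comparison principle.

\begin{prop}[{\cite[Section 1.2]{GL23}, \cite[Propositions 2.3 and 2.4]{LPT21}}]\label{prop: domination}
Let $u,v$ be bounded $\omega$-psh functions. Then $u\geq v$ in each of the following cases:
\begin{enumerate}
\item $\omega_u^n\leq\tau\omega_v^n$ on $\{u<v\}$ for some $\tau<1$;
\item $\omega_u^n\leq e^{\lambda u}f\omega^n$ and $\omega_v^n\geq e^{\lambda v}f\omega^n$ for some $\lambda>0$ and some density $f$.
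\end{enumerate}
\end{prop}

\begin{theorem}\label{thm: existence}
Let $f\neq0$ be a density with $\|f\|_p\leq A$.
\begin{enumerate}
\item For each $\lambda>0$ the equation $\omega_u^n=e^{\lambda u}f\omega^n$ has a unique bounded $\omega$-psh solution, and this solution is continuous.
\item Equation \eqref{eq: MA} has a bounded solution for exactly one constant $c=c(f)$, and all its bounded solutions $u$ are continuous. If $\int_Xf\omega^n\geq 1/A$, then $c(f)$, $1/c(f)$ and $\osc_Xu$ are uniformly bounded.
\item If $f$ is admissible, then $\int_Xf\omega^n\geq V_A$ for a uniform constant $V_A>0$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 0.1]{Ng16} and part (3) is \cite[Proposition 2.4]{KN19}. For (2) see \cite{KN15,Ng16}, \cite[Section 2.1]{GL23} and \cite[Section 4.1]{LPT21}. These references assume a lower bound on $\int_Xf^{1/n}\omega^n$, which follows from our assumptions by H\"older's inequality. By (2) and (3), solutions for admissible densities with $\|f\|_p\leq A$ have uniformly bounded oscillation.

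\begin{theorem}[{\cite[Theorem 1.1]{LPT21}}]\label{thm: LPT}
Let $f,g$ be densities with $L^p$ norm at most $A$ and integral at least $1/A$. If $u,v$ are bounded $\omega$-psh functions with $\omega_u^n=e^uf\omega^n$ and $\omega_v^n=e^vg\omega^n$, then $\|u-v\|_\infty\leq C\|f-g\|_p^{1/n}$ for a uniform constant $C$.
\end{theorem}

The following compactness property is known \cite{KN15}; we include the short proof.

\begin{lemma}\label{lem: compact}
The set of all $u\in\cS_f$ with $\sup_Xu=0$, where $f$ ranges over the admissible densities with $\|f\|_p\leq A$, is relatively compact in $C^0(X)$.
\end{lemma}

\begin{proof}
The set is relatively compact in $L^1$. It suffices to show that two of its elements $u\neq v$ are uniformly close when they are close in $L^1$. Say $u\in\cS_f$. Fix $1<q<p$ and $\delta>0$, and set $E=\{u<v-\delta\}$. Then
\[
\|\one_Ef\|_q\leq\sigma:=A\,(\|u-v\|_1/\delta)^{1/q-1/p}.
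\]
Theorem \ref{thm: existence}(2), applied in $L^q$ to $1+\sigma^{-1}\one_Ef$, gives an $\omega$-psh function $\rho$ with $0\leq v-\rho\leq C$ and $\omega_\rho^n\geq (C\sigma)^{-1}\one_Ef\omega^n$. Assume that $t:=(2C\sigma)^{1/n}<1$ and set $\phi=(1-t)v+t\rho-\delta$. Then $\{u<\phi\}\subset E$, and $\omega_\phi^n\geq t^n\omega_\rho^n\geq2\omega_u^n$ on $E$. Proposition \ref{prop: domination} yields $u\geq\phi\geq v-\delta-Ct$. We conclude by exchanging $u$ and $v$.
\end{proof}

\begin{lemma}\label{lem: constant}
Let $f,g,f_j$ be densities.
\begin{enumerate}
\item If $\omega_v^n\geq\tau f\omega^n$ for some bounded $\omega$-psh function $v$, then $c(f)\geq\tau$. In particular $f\leq g$ implies $c(f)\geq c(g)$.
\item If $f,g\neq 0$ and $0<t<1$, then $c(f^{1-t}g^t)\geq c(f)^{1-t}c(g)^t$.
\item If $f_j\to f$ weakly in $L^p$, then $c(f_j)\to c(f)$ in $(0,+\infty]$.
\end{enumerate}
\end{lemma}

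\begin{proof}
If $c(f)<\tau$ and $u$ solves \eqref{eq: MA}, Proposition \ref{prop: domination}(1) gives $u\geq v+a$ for every $a\in\R$, which is absurd. This proves (1). Part (2) follows from (1) and Proposition \ref{prop: mixed}.

In (3) the norms $\|f_j\|_p$ are bounded. Assume first that $f\neq0$. Then $c(f_j)$ stays in a compact subset of $(0,+\infty)$ for $j$ large. By Lemma \ref{lem: compact}, any subsequence has a further subsequence along which $c(f_j)\to c$ and normalized solutions converge uniformly to some $u$. Then $\omega_u^n=cf\omega^n$, so $c=c(f)$.

Assume now that $f=0$. If $c(f_j)$ were bounded along a subsequence, the admissible densities $c(f_j)f_j$ would be bounded in $L^p$ with integral tending to $0$. This contradicts Theorem \ref{thm: existence}(3).
\end{proof}

Given a density $f\neq0$, we set
\begin{equation}\label{eq: P}
P(\psi)=-\log c(e^{\psi}f),\qquad \psi\in L^\infty(X).
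\end{equation}
By Lemma \ref{lem: constant}, $P$ is convex, increasing, and continuous under bounded a.e. convergence. Since $P(\psi+a)=P(\psi)+a$ for $a\in\R$, it is $1$-Lipschitz for the sup norm.

\section{The set of solutions}\label{sect: structure}

In this section $f$ is an admissible density with $\|f\|_p\leq A$.

\subsection{Critical sets}

We have $c(\one_Ef)\geq1$ for every Borel set $E$, with equality exactly when $E$ is critical. Lemma \ref{lem: constant} and Theorem \ref{thm: existence}(3) give the following facts, which we use freely.
\begin{itemize}
\item A Borel set containing a critical set is critical.
\item The intersection of a decreasing sequence of critical sets is critical.
\item A critical set $E$ satisfies $\int_Ef\omega^n\geq V_A$.
\end{itemize}
If $E$ is critical then $\one_Ef$ is admissible, and a set $F$ is critical for $\one_Ef$ if and only if $E\cap F$ is critical for $f$.

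The next lemma is the basic estimate of the paper.

\begin{lemma}\label{lem: key}
Let $\e\geq0$, and let $u,v$ be continuous $\omega$-psh functions such that
\[
\omega_u^n\leq e^{\e}f\omega^n,\qquad\omega_v^n\geq e^{-\e}f\omega^n.
\]
Set $m=\min_X(u-v)$ and $E=\{u-v<m+s\}$, where $s>0$. If $c(\one_Ef)\geq e^\kappa$ for some $0<\kappa\leq1$, then
\[
\kappa s\leq2\e\,(C+\osc_Xu+\osc_Xv)
\]
for a uniform constant $C$.
\end{lemma}

\begin{proof}
Since $c(f)=1$ we have $E\neq X$, so $s\leq\osc_X(u-v)$. This settles the case $2\e\geq\kappa$. Assume that $2\e<\kappa$.

The function $b\mapsto c(e^\kappa\one_Ef+b)$ is continuous on $[0,1]$. It is at least $1$ at $b=0$, and at most $c(1)=1$ at $b=1$. Hence $h=e^\kappa\one_Ef+b$ is admissible for some $b\in[0,1]$. Pick $\rho\in\cS_h$. As $\|h\|_p$ is uniformly bounded, $\osc_X\rho\leq C$. After adding a constant to $\rho$ we have $0\leq v-\rho\leq D:=C+\osc_Xv$.

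Let $2\e/\kappa<t<1$ and $\phi=(1-t)v+t\rho+m+s$. Then $\{u<\phi\}\subset E$. On $E$, Proposition \ref{prop: mixed} gives
\[
\omega_\phi^n\geq(e^{-\e}f)^{1-t}h^t\omega^n\geq e^{t\kappa-\e}f\omega^n\geq e^{t\kappa-2\e}\omega_u^n.
\]
By Proposition \ref{prop: domination}(1), $u\geq\phi\geq v+m+s-tD$ on $X$. Therefore $s\leq tD$, and we let $t$ decrease to $2\e/\kappa$.
\end{proof}

A \emph{subsolution} for $f$ is a continuous $\omega$-psh function $v$ with $\omega_v^n\geq f\omega^n$. By Proposition \ref{prop: mixed}, the set $\Sub_f$ of subsolutions is convex and stable under maxima.

\begin{coro}\label{cor: min set}
If $u\in\cS_f$ and $v\in\Sub_f$, then the set where $u-v$ attains its minimum is critical.
\end{coro}

\begin{proof}
By Lemma \ref{lem: key} with $\e=0$, the set $\{u-v<m+s\}$ is critical for every $s>0$. Take the intersection over $s=1/k$.
\end{proof}

\subsection{Finitely many constants}

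Say that $x,y\in X$ are \emph{equivalent} if $(v-v')(x)=(v-v')(y)$ for all $v,v'\in\Sub_f$. The equivalence classes are compact. A class is called \emph{static} if it is a critical set.

\begin{prop}\label{prop: static}
For every critical set $E$ there is a static class $K$ such that $E\cap K$ is critical.
\end{prop}

\begin{proof}
Fix $u\in\cS_{\one_Ef}$. For $v\in\Sub_f$ let $M(v)$ be the set where $u-v$ attains its minimum. Since $v$ is also a subsolution for $\one_Ef$, Corollary \ref{cor: min set} shows that $E\cap M(v)$ is critical for $f$.

The space $C^0(X)$ is separable. So there is a sequence $(v_k)_{k\geq1}$ in $\Sub_f$ such that every element of $\Sub_f$ is the uniform limit of a subsequence. Let $U_0=X$ and pick any $w_0\in\Sub_f$. We construct open sets $U_k$ and functions $w_k\in\Sub_f$ such that
\[
M(w_k)\subset U_k,\qquad\overline{U_k}\subset U_{k-1},\qquad\osc_{\overline{U_k}}(u-v_k)\leq1/k .
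\]

Suppose that $U_{k-1}$ and $w_{k-1}$ are given, and write $a=u-w_{k-1}$, $b=u-v_k$. Let $M'$ be the compact set where $b$ attains its minimum over $M(w_{k-1})$. Since $M'\subset U_{k-1}$ and $b$ is constant on $M'$, a small neighbourhood $U_k$ of $M'$ satisfies the last two conditions. For $0<t<1$ set $w^t=(1-t)w_{k-1}+tv_k\in\Sub_f$. If $x_t\in M(w^t)$ and $y\in M'$, then
\[
(1-t)a(x_t)+tb(x_t)\leq(1-t)a(y)+tb(y),\qquad a(x_t)\geq a(y).
\]
It follows that $b(x_t)\leq b(y)$, and that $a(x_t)\to a(y)$ as $t\to0$. So every cluster point of $x_t$ lies in $M'$. Thus $M(w^t)\subset U_k$ for small $t$, and we take $w_k=w^t$ for such a $t$.

Each set $E\cap\overline{U_k}$ is critical. Hence so is $E\cap Z$, where $Z=\bigcap_k\overline{U_k}$; in particular $Z\neq\emptyset$. By the choice of $(v_k)$, the function $u-v$ is constant on $Z$ for every $v\in\Sub_f$. Therefore $Z$ lies in a single class $K$. Both $E\cap K$ and $K$ contain $E\cap Z$, so they are critical.
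\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: structure}]
Proposition \ref{prop: static} with $E=X$ shows that static classes exist. They are disjoint, and each has mass at least $V_A$ for $f\omega^n$. So there are finitely many of them, say $K_1,\dots,K_N$, with
\[
1\leq N\leq V_A^{-1}\int_Xf\omega^n.
\]
Property (1) holds by definition. Choose $x_i\in K_i$ and set
\[
\ev(v)=(v(x_1),\dots,v(x_N)),\qquad\cB=\ev(\Sub_f).
\]
The set $\cB$ is convex, and stable under maxima and under adding constants.

\smallskip
\emph{Step 1: $\ev$ is isometric on $\cS_f$.} Let $u,v\in\cS_f$. By Corollary \ref{cor: min set} and Proposition \ref{prop: static}, the set where $u-v$ is minimal meets some $K_i$. As $u-v$ is constant on $K_i$, we get $\min_X(u-v)=\min_i(u-v)(x_i)$. Exchanging $u$ and $v$ gives the same identity for the maximum.

\smallskip
\emph{Step 2: $\ev(\cS_f)=\cB$.} Let $v_0\in\Sub_f$, and choose $u\in\cS_f$ with $u\geq v_0$. Using Theorem \ref{thm: existence}(1), define $v_{k+1}$ inductively by
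\[
\omega_{v_{k+1}}^n=e^{v_{k+1}-v_k}f\omega^n.
\]
Suppose that $v_k\in\Sub_f$ and $v_k\leq u$. Then $\omega_{v_k}^n\geq e^{v_k-v_k}f\omega^n$ and $\omega_u^n\leq e^{u-v_k}f\omega^n$. Proposition \ref{prop: domination}(2), applied with the density $e^{-v_k}f$, gives $v_k\leq v_{k+1}\leq u$. In particular $v_{k+1}\in\Sub_f$, and the induction continues.

On $K_i$ the function $v_{k+1}-v_k$ equals a constant $b\geq0$. Thus $\omega_{v_{k+1}}^n\geq e^b\one_{K_i}f\omega^n$, and Lemma \ref{lem: constant}(1) gives $1=c(\one_{K_i}f)\geq e^b$. Hence $b=0$, and $\ev(v_k)=\ev(v_0)$ for all $k$.

The densities $e^{v_{k+1}-v_k}f$ are bounded in $L^p$. By Lemma \ref{lem: compact}, the bounded increasing sequence $(v_k)$ converges uniformly. Its limit belongs to $\cS_f$ and has the same image as $v_0$.

Since $\cS_f$ is closed in $C^0(X)$, Steps 1 and 2 show that $\cB$ is closed. This proves (2).

\smallskip
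\emph{Step 3: $\cB$ has non-empty interior.} Let $W$ be the linear span of the symmetric convex set $\cB-\cB$. For $i\neq j$ the points $x_i,x_j$ are not equivalent, so $W$ is not contained in the hyperplane $\{b_i=b_j\}$. Hence some vector $b=a'-a$, with $a,a'\in\cB$, has pairwise distinct coordinates. For every $t\in\R$ we have
\[
\big(\max(t,b_i)\big)_{i}=\max\big(a+t(1,\dots,1),\,a'\big)-a\in W.
\]
These vectors span $\R^N$, so $W=\R^N$. This proves (3).

\smallskip
Finally, the space of normalized solutions is compact by Lemma \ref{lem: compact}. The map $\ev$ sends it homeomorphically onto $\cB/\R(1,\dots,1)$. This is therefore a compact convex set with non-empty interior in a vector space of dimension $N-1$, hence a topological ball.
\end{proof}

\begin{rema}
Following \cite{GL23}, let $v_-(\omega)$ and $v_+(\omega)$ be the infimum and the supremum of $\int_X\omega_u^n$ over bounded $\omega$-psh functions. A critical set of an admissible density has mass at least $v_-(\omega)$. Hence $N\leq v_+(\omega)/v_-(\omega)$ when $v_-(\omega)>0$, and all nonzero densities are indecomposable when $v_+(\omega)<2v_-(\omega)$. In general $v_+(\omega)$ can be infinite \cite{XZ26}.
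\end{rema}

\subsection{A distinguished solution}

Let $P$ be defined by \eqref{eq: P}, so that $P(0)=0$, and set
\[
P'(\psi)=\inf_{t>0}t^{-1}P(t\psi).
\]
This functional is finite and $1$-Lipschitz for the sup norm, and $P'(\psi+a)=P'(\psi)+a$ for $a\in\R$. Theorem \ref{thm: discount} follows from the next statement, applied to the density $c(f)f$.

\begin{theorem}
Let $u_\lambda$ solve $\omega_{u_\lambda}^n=e^{\lambda u_\lambda}f\omega^n$. As $\lambda\to0$, $u_\lambda$ converges uniformly to a function $u_*\in\cS_f$. It is the largest $v\in\Sub_f$ such that $P'(v)\leq0$.
\end{theorem}

\begin{proof}
Fix $u\in\cS_f$. By Proposition \ref{prop: domination}(2), $u-\max_Xu\leq u_\lambda\leq u-\min_Xu$. By Lemma \ref{lem: compact}, the family $(u_\lambda)_{0<\lambda\leq1}$ is relatively compact in $C^0(X)$. Let $u_*$ be a cluster point as $\lambda\to0$. Then $u_*\in\cS_f$. The equation says that $P(\lambda u_\lambda)=0$. Hence $P'(u_\lambda)\leq0$, and so $P'(u_*)\leq0$.

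It remains to prove that $v\leq u_*$ for every $v\in\Sub_f$ with $P'(v)\leq0$, since this determines $u_*$. Subtracting a small constant from $v$, we may assume that $P'(v)<0$. Then $\eta:=-P(tv)>0$ for some $t>0$. By the definition of $P$ there is a continuous $\omega$-psh function $\phi$ with $\omega_\phi^n=e^{\eta+tv}f\omega^n$. For $0<\lambda<t$ set
\[
v_\lambda=(1-\lambda/t)v+(\lambda/t)\phi .
\]
Proposition \ref{prop: mixed} gives $\omega_{v_\lambda}^n\geq e^{\lambda(v+\eta/t)}f\omega^n$. For small $\lambda$ we have $v_\lambda\leq v+\eta/t$, hence $\omega_{v_\lambda}^n\geq e^{\lambda v_\lambda}f\omega^n$. Thus $v_\lambda\leq u_\lambda$ by Proposition \ref{prop: domination}(2), and in the limit $v\leq u_*$.
\end{proof}

\section{Stability of solutions}\label{sect: stability}

\subsection{Arbitrary densities}

As in \cite{LPT21}, we first turn a small $L^p$ perturbation of the density into a small multiplicative one.

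\begin{lemma}\label{lem: reduction}
Let $f,g$ be admissible densities with $L^p$ norm at most $A$, and let $v\in\cS_g$. There is a continuous $\omega$-psh function $w$ such that
\[
|w-v|\leq\e,\qquad e^{-\e}f\omega^n\leq\omega_w^n\leq e^{\e}f\omega^n,\qquad\e:=C\|f-g\|_p^{1/n}.
\]
The constant $C$ is uniform, and $\osc_Xw$ is uniformly bounded.
\end{lemma}

\begin{proof}
We may assume that $\sup_Xv=0$, so that $v$ is uniformly bounded. Let $w$ solve $\omega_w^n=e^{w-v}f\omega^n$, and apply Theorem \ref{thm: LPT} to the densities $e^{-v}f$ and $e^{-v}g$.
\end{proof}

Next we show that an almost critical set must nearly fill one piece of any fine partition.

\begin{lemma}\label{lem: density}
There is a uniform constant $r>0$ with the following property. Let $f$ be admissible with $\|f\|_p\leq A$, and let $(Q_j)$ be a finite Borel partition of $X$ into sets of diameter at most $r$. If a Borel set $E$ satisfies
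\[
\int_{E\cap Q_j}f\omega^n\leq\frac78\int_{Q_j}f\omega^n\quad\text{for all }j,
\]
then $c(\one_Ef)\geq e^{1/8}$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $f_k,E_k$, for partitions of mesh tending to $0$. After extraction, $f_k\to f$ and $\one_{E_k}f_k\to h$ weakly in $L^p$. By Lemma \ref{lem: constant}(3), $c(f)=1$ and $c(h)\leq e^{1/8}$. If $\chi\geq0$ is continuous, its uniform continuity gives
\[
\int_{E_k}\chi f_k\omega^n\leq\frac78\int_X\chi f_k\omega^n+o(1).
\]
Therefore $h\leq\frac78f$, so that $c(h)\geq\frac87>e^{1/8}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: stability}]
Take $r$ from Lemma \ref{lem: density}, and $w,\e$ from Lemma \ref{lem: reduction}. Write $\langle\cdot\rangle_j$ for the average over $Q_j$ with respect to $f\omega^n$, and set $\Lambda=\|u-w\|_\infty$. Since $|w-v|\leq\e$, it suffices to prove that
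\[
\Lambda\leq C\e+2\max_j|\langle u-w\rangle_j|.
\]
We may assume that $\Lambda>0$. Both $\omega_u^n$ and $\omega_w^n$ lie between $e^{-\e}f\omega^n$ and $e^{\e}f\omega^n$. Exchanging $u$ and $w$ if needed, we may thus assume that $\min_X(u-w)=-\Lambda$. Set $E=\{u-w<-3\Lambda/4\}$.

If $c(\one_Ef)\geq e^{1/8}$, then Lemma \ref{lem: key} with $s=\Lambda/4$ gives $\Lambda\leq C\e$. Otherwise, by Lemma \ref{lem: density}, the set $E$ carries more than $7/8$ of the mass of some piece $Q_j$. This piece has positive mass, and
\[
\langle u-w\rangle_j\leq-\frac78\cdot\frac{3\Lambda}4+\frac{\Lambda}8\leq-\frac\Lambda2 .
\]
The estimate holds in both cases.
\end{proof}

\subsection{Indecomposable densities}

Note that $f$ is decomposable if and only if some Borel set $E$ and its complement are both critical. This property passes to weak limits, in the following strong sense.

\begin{lemma}\label{lem: limit}
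Let $f_k$ be admissible densities converging weakly to $f$ in $L^p$. Assume that there are Borel sets $E_k$ with $c(\one_{E_k}f_k)\to1$ and $c(\one_{X\setminus E_k}f_k)\to1$. Then $f$ is admissible and decomposable.
\end{lemma}

\begin{proof}
After extraction, $\one_{E_k}f_k$ converges weakly to some $h$ with $0\leq h\leq f$. By Lemma \ref{lem: constant}(3),
\[
c(f)=c(h)=c(f-h)=1.
\]

We claim that $F_\delta=\{h\geq e^{-\delta}f\}$ is critical for $f$, for each $\delta>0$. If not, there are $\tau>1$ and a bounded $\omega$-psh function $\rho$ with $\omega_\rho^n\geq\tau^n\one_{F_\delta}f\omega^n$. Take $u\in\cS_f$ and $\phi=(1-t)u+t\rho$. Proposition \ref{prop: mixed} gives
\[
\omega_\phi^n\geq(1-t+t\tau)^nh\,\omega^n\ \text{ on }F_\delta,\qquad\omega_\phi^n\geq(1-t)^ne^\delta h\,\omega^n\ \text{ on }X\setminus F_\delta .
\]
For small $t>0$ both factors exceed $1$. Then $c(h)>1$ by Lemma \ref{lem: constant}(1), a contradiction.

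Letting $\delta\to0$, we see that $\{h=f\}$ is critical. The same argument for $f-h$ shows that $\{h=0\}$ is critical. The intersections of these two sets with $\{f>0\}$ are critical and disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: generic}(1)]
Enlarge $A$ so that $\|f\|_p\leq A$ on $\mathcal K$. The set $\mathcal{K}$ is weakly sequentially compact. By Lemma \ref{lem: limit} there is $\kappa\in(0,1]$ such that
\[
\max\big(c(\one_Ef),\,c(\one_{X\setminus E}f)\big)\geq e^\kappa
\]
for all $f\in\mathcal{K}$ and all Borel sets $E$.

Take $w,\e$ from Lemma \ref{lem: reduction} and set $s=\frac12\osc_X(u-w)$. If $s>0$, the sets
\[
E=\{u-w<\min_X(u-w)+s\},\qquad F=\{w-u<\min_X(w-u)+s\}
\]
are disjoint. Hence $c(\one_Ef)\geq e^\kappa$ or $c(\one_Ff)\geq e^\kappa$. In either case Lemma \ref{lem: key} gives $s\leq C\e/\kappa$. Since $\sup_Xu=\sup_Xv$, the function $u-v$ vanishes somewhere, and so
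\[
\|u-v\|_\infty\leq\osc_X(u-v)\leq2s+2\e\leq C'\|f-g\|_p^{1/n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: generic}(2)]
If $\psi_k\to\psi$ uniformly, then $c(e^{\psi_k}f)e^{\psi_k}f\to c(e^\psi f)e^\psi f$ in $L^p$. So openness follows from Lemma \ref{lem: limit}.

For density we use the convex functional $P$ of \eqref{eq: P}. Given $\psi,\chi\in L^\infty(X)$, set
\[
J_\psi(\chi)=\inf_{t>0}\frac{P(\psi+t\chi)+P(\psi-t\chi)-2P(\psi)}{t}.
\]
This is the sum of the one-sided derivatives of $P$ at $\psi$ in the directions $\chi$ and $-\chi$. Thus $J_\psi$ is a seminorm.

Let $\mathcal D$ be a countable set of smooth functions which is dense in $C^0(X,[0,1])$. For $\chi\in\mathcal D$, consider
\[
G_\chi=\{\psi\in C^\infty(X):J_\psi(\chi)<1/2\}.
\]
This set is open, because $\psi\mapsto J_\psi(\chi)$ is an infimum of continuous functions. It is dense, because the convex function $t\mapsto P(\psi+t\chi)$ is differentiable outside a countable set. By Baire's theorem, $G=\bigcap_{\chi\in\mathcal D}G_\chi$ is dense in $C^\infty(X)$.

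Suppose that $e^\psi f$ is decomposable, and let $E$ and $X\setminus E$ be critical for it. For $t>0$ we have
\[
e^{\psi+t\one_E}f\geq e^t\one_Ee^\psi f,\qquad e^{\psi-t\one_E}f\geq\one_{X\setminus E}e^\psi f.
\]
Hence $P(\psi+t\one_E)\geq P(\psi)+t$ and $P(\psi-t\one_E)\geq P(\psi)$, so $J_\psi(\one_E)\geq1$. Choose $\chi_j\in\mathcal D$ converging to $\one_E$ a.e. Then
\[
J_\psi(\chi_j-\one_E)\leq P(\psi+\chi_j-\one_E)+P(\psi-\chi_j+\one_E)-2P(\psi)\longrightarrow0 .
\]
Thus $J_\psi(\chi_j)\geq1/2$ for large $j$, and $\psi\notin G$. So $e^\psi f$ is indecomposable for every $\psi\in G$.
\end{proof}

For the last part of Theorem \ref{thm: generic} we need a strong minimum principle. Its proof is a local, one-sided form of the estimate of the Laplacian mass on collars due to Ko{\l}odziej and Nguy\^en \cite[Section 3]{KN19}.

\begin{prop}\label{prop: strong}
Let $g\leq f$ be admissible densities, $u\in\cS_g$ and $v\in\cS_f$. Let $M$ be the set where $u-v$ is minimal, and let $\Omega$ be a connected open set with $1/f\in L^\infty_{\rm loc}(\Omega)$. If $M\cap\Omega$ has positive volume, then $\Omega\subset M$.
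\end{prop}

\begin{proof}
Since $\Omega$ is connected, it suffices to show that a coordinate ball $B\Subset\Omega$ is contained in $M$ as soon as $B\cap M$ has positive volume. Suppose that this fails. We may assume that $w=u-v$ has minimum $0$. There are $s_0,\gamma>0$ such that $B\cap\{w=0\}$ and $B\cap\{w>2s_0\}$ both have volume at least $\gamma$.

By \cite[Proposition 3.4]{LPT21}, $u$ and $v$ are uniform limits of smooth strictly $\omega$-psh functions $u_j$ and $v_j$, whose Monge-Amp\`ere densities $g_j,f_j$ converge to $g,f$ in $L^p$. Indeed, one solves the exponential equation with smooth positive approximations of the densities. Choosing the approximations of $f$ bounded below on $B$, we can also arrange that $f_j\geq c_0>0$ on $B$. Set
\[
w_j=u_j-v_j,\qquad T_j=\sum_{k=0}^{n-1}\omega_{u_j}^k\wedge\omega_{v_j}^{n-1-k}.
\]
Then $dd^cw_j\wedge T_j=(g_j-f_j)\omega^n$, and $\int_X(g_j-f_j)_+\omega^n\to0$ because $g\leq f$. By the Chern-Levine-Nirenberg inequality, the total variations of $dd^cT_j$ and of $\omega_{v_j}\wedge\omega^{n-1}$ are bounded. The constants below do not depend on $j$ or $s$.

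Fix $0<s\leq s_0/2$, and take $j$ so large that $|w_j-w|\leq s$. The function $\Psi(t)=(4s-t)_+^3$ is $C^2$, convex and non-increasing. By Stokes' theorem,
\begin{align*}
\int_X\Psi''(w_j)\,dw_j\wedge d^cw_j\wedge T_j&=\int_X\Psi(w_j)\,dd^cT_j-\int_X\Psi'(w_j)(g_j-f_j)\omega^n\\
&\leq Cs^3+o(1)
\end{align*}
as $j\to\infty$. Since $\Psi''\geq12s$ on $(-\infty,2s]$, for large $j$ we obtain
\begin{equation}\label{eq: energy}
\int_{\{w_j\leq2s\}}dw_j\wedge d^cw_j\wedge\omega_{v_j}^{n-1}\leq Cs^2.
\end{equation}

Set $D_{j,s}=B\cap\{s<w_j<2s\}$. The sets $B\cap\{w_j\leq s\}$ and $B\cap\{w_j\geq2s\}$ have volume at least $\gamma$. The $L^1$ Poincar\'e inequality on $B$, applied to $\min(\max(w_j,s),2s)$, gives
\[
\int_{D_{j,s}}|\nabla w_j|\,\omega^n\geq C^{-1}s .
\]
Diagonalizing $\omega_{v_j}$ with respect to $\omega$, we also have the pointwise bound
\[
f_j|\nabla w_j|^2\leq C\;\frac{\omega_{v_j}\wedge\omega^{n-1}}{\omega^n}\cdot\frac{dw_j\wedge d^cw_j\wedge\omega_{v_j}^{n-1}}{\omega^n}.
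\]
These two inequalities, \eqref{eq: energy} and the Cauchy-Schwarz inequality yield
\[
\int_{D_{j,s}}\omega_{v_j}\wedge\omega^{n-1}\geq C^{-1}
\]
for large $j$. Apply this with $s=2^{-l}s_0$, $l=1,\dots,L$, and with $j$ large depending on $L$. The sets $D_{j,s}$ are disjoint, so $\int_X\omega_{v_j}\wedge\omega^{n-1}\geq L/C$. For $L$ large this is a contradiction.\end{proof}

\begin{coro}\label{cor: components}
Let $f$ be admissible, and let $\Omega$ be an open set such that $1/f\in L^\infty_{\rm loc}(\Omega)$ and $f=0$ a.e. outside $\Omega$. Then every critical set contains a connected component of $\Omega$, up to a null set. In particular $N$ is at most the number of components of $\Omega$.
\end{coro}

\begin{proof}
Let $E$ be critical, $u\in\cS_{\one_Ef}$ and $v\in\cS_f$. Let $M$ be the set where $u-v$ is minimal. By Corollary \ref{cor: min set} for the density $\one_Ef$, the set $E\cap M$ is critical. So it meets some component $\Omega'$ of $\Omega$ in a set of positive volume. By Proposition \ref{prop: strong}, $u-v$ is constant on $\Omega'$. Hence $\one_Ef=f$ a.e. on $\Omega'$, where $f>0$ a.e.
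\end{proof}

When $\Omega$ is connected, any two critical sets therefore intersect. This proves Theorem \ref{thm: generic}(3).

\subsection{Examples}

We finish by checking that no bound on $N$ in terms of $X$ alone is possible, and that the averages in Theorem \ref{thm: stability} cannot be reduced to a single one.

\begin{prop}\label{prop: example}
Let $n\geq3$ and $N\geq1$. There are a Hermitian metric $\omega$ on $\mathbb{P}^n$ and a smooth admissible density $f$ with exactly $N$ static classes.
\end{prop}

\begin{proof}
Let $L=\{z''=0\}$ be a line, in unitary homogeneous coordinates $z=(z',z'')\in\mathbb{C}^2\times\mathbb{C}^{n-1}$. Set $t=\log(|z''|^2/|z'|^2)$ and $U=\{t<-R\}$, where $R$ is large. Choose a smooth function $\chi$ on $\R$ such that
\[
\chi'(t)=\frac{e^t}{1+e^t}\ \text{ for }t\leq-R-1,\qquad\chi''>0\ \text{ for }t<-R,\qquad\chi'=1\ \text{ for }t\geq-R.
\]
The form
\begin{align*}
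\alpha_L&=dd^c\big(\log|z'|^2+\chi(t)\big)\\
&=(1-\chi')\,dd^c\log|z'|^2+\chi'\,dd^c\log|z''|^2+\chi''\,dt\wedge d^ct
\end{align*}
is smooth, closed and semipositive on $\mathbb{P}^n$. It differs from $\omega_{FS}=dd^c\log|z|^2$ by $dd^c$ of a smooth function, and it is positive on the connected set $U$. Outside $U$ it is pulled back from $\mathbb{P}^{n-2}$, so $\alpha_L^{n-1}=0$ there.

Since $n\geq3$, we can choose $N$ disjoint lines, and $R$ so large that the corresponding sets $\overline{U_i}$ are disjoint. Denote the forms by $\alpha_i$, and write $\omega_{FS}=\alpha_i+dd^c\psi_i$. Pick smooth functions $0\leq\xi_i\leq1$ with disjoint supports, such that $\xi_i=1$ near $\overline{U_i}$. Pick also a smooth function $\beta\geq0$ whose zero set is $\bigcup_i\overline{U_i}$. Set
\[
\alpha=\sum_i\xi_i\alpha_i+\beta\,\omega_{FS},\qquad\psi=\delta\sum_i\xi_i\psi_i,\qquad\omega=\alpha+dd^c\psi .
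\]
Near $\overline{U_i}$ we have $\omega\geq\delta\omega_{FS}$ for $0<\delta<1$, and away from these sets $\alpha>0$. So $\omega$ is a Hermitian metric when $\delta$ is small. Define $f$ by $f\omega^n=\sum_i\alpha_i^n$. It is smooth, and $\{f>0\}=\bigcup_iU_i$.

For $a\in\R^N$ set $v_a=-\psi+\sum_ia_i\xi_i$. The forms $dd^c\xi_i$ are supported where $\alpha>0$. Hence for small $a$ the form $\omega_{v_a}=\alpha+\sum_ia_i\,dd^c\xi_i$ is semipositive, and it equals $\alpha_i$ on $U_i$. Thus $\omega_{v_a}^n\geq f\omega^n$, and $c(f)\geq1$.

Let $c_i=c(\one_{U_i}f)$, and let $\phi$ solve $\omega_\phi^n=c_i\alpha_i^n$. The form $\alpha_i^{n-1}$ is closed and vanishes outside $U_i$. Stokes' theorem and Proposition \ref{prop: mixed}, applied to $\phi$ and $v_0$, give
\[
\int_{\mathbb{P}^n}\alpha_i^n=\int_{\mathbb{P}^n}\alpha\wedge\alpha_i^{n-1}=\int_{\mathbb{P}^n}\omega_\phi\wedge\alpha_i^{n-1}\geq c_i^{1/n}\int_{\mathbb{P}^n}\alpha_i^n .
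\]
Therefore $1\leq c(f)\leq c_i\leq1$. So $f$ is admissible and each $U_i$ is critical.

By Proposition \ref{prop: static}, each $U_i$ meets a static class. These classes are distinct, because $v_a-v_0=a_i$ on $U_i$. By Corollary \ref{cor: components} there are no others.
\end{proof}

\end{document}
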